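\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{theom}{Theorem}
\renewcommand{\thetheom}{\Alph{theom}}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bu}{\bar{\mathfrak u}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Haar components of quantum limits]{Haar components of quantum limits for orthogonal groups, tube domains and other non-split groups}
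\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weak limits of the densities of joint eigenfunctions on compact irreducible locally symmetric spaces of rank at least two, without Hecke operators. Anantharaman and Silberman found a Haar component in every non-degenerate limit on certain quotients of $SL_n(\R)$. We prove that such a component exists for every cocompact irreducible lattice, provided that one simple factor of the group has restricted root system of type $A$, $B$, $C$, $D$, $E_6$ or $E_7$. The root multiplicities are arbitrary. The result covers all higher rank groups $SO(k,l)$, all higher rank tube domains, the complex classical groups of higher rank, and products of real hyperbolic spaces of any dimensions. The orthogonal groups require a separate argument, which rests on the decay of spherical averages of Fourier transforms of fractal measures.
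\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semisimple Lie group with finite centre, $K$ a maximal compact subgroup and $\Gamma$ a cocompact lattice. Put $X=\Gamma\backslash G$ and $Y=X/K$. Consider $L^2$-normalized joint eigenfunctions $\phi_j$ of the invariant differential operators on $Y$, with spectral parameters $\lambda_j$. The sequence is \emph{non-degenerate} if $|\lambda_j|\to\infty$ and $\lambda_j/|\lambda_j|$ tends to a point on no wall of the Weyl chambers. A weak-$*$ limit of $|\phi_j|^2dy$ along such a sequence is a \emph{non-degenerate quantum limit}. The following theorem is proved in~\cite{AS}.

\begin{theom}[N. Anantharaman and L. Silberman]\label{thmAS}
Let $G=SL_n(\R)$, $n\geqslant3$. Suppose that $n=3$, or that $\Gamma$ is associated with a division algebra over $\mathbb Q$. Then every non-degenerate quantum limit $\bar\mu$ satisfies $\bar\mu\geqslant c\,dy$ with an explicit $c>0$.
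\end{theom}

\begin{rem}
A measure with this property, for some $c>0$, is said to have a \emph{Haar component}.
\end{rem}

Here is some background. The Quantum Unique Ergodicity conjecture of Rudnick and Sarnak~\cite{RS}, in the higher rank setting of Silberman and Venkatesh~\cite{SV1}, asks whether $\bar\mu=dy$. For Hecke eigenfunctions this is known on compact congruence surfaces~\cite{Li} and for division algebras of prime degree~\cite{SV2}, among other cases. Theorem~\ref{thmAS} uses no Hecke operators. It combines measure rigidity with an entropy bound of the kind proved in~\cite{AN}.

That bound gives at most half of the maximal entropy, and closed orbits of large subgroups carry more. For this reason the argument of~\cite{AS} gives only a dichotomy for general lattices in $SL_4(\R)$, and its authors observe that it does not seem to go further. The gap is especially wide for $SO(k,l)$. A closed orbit of $SO(k,l-1)$ carries a proportion of the maximal entropy that tends to one as $l\to\infty$.

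In rank one there is a weaker conclusion of the same nature~\cite{DJ}.

\begin{theom}[S. Dyatlov and L. Jin]\label{thmDJ}
Let $\Omega$ be a nonempty open subset of a compact connected hyperbolic surface. Then $\|\phi\|_{L^2(\Omega)}\geqslant c(\Omega)\|\phi\|_{L^2}$ for all Laplace eigenfunctions $\phi$, with $c(\Omega)>0$.
\end{theom}

Closed orbits also limit the extensions of Theorem~\ref{thmDJ} in~\cite{ADM} and~\cite{KM}. There the support of a limit measure is shown to contain the cosphere bundle of a totally geodesic submanifold.

\bigskip
This leaves the question of whether a Haar component exists when the lattice does admit large closed orbits. Call a noncompact simple group \emph{admissible} if its restricted root system is of type $A$, $B$, $C$, $D$, $E_6$ or $E_7$. Up to isogeny, these are the simple groups among
\begin{gather*}
SL_n(\R),\ SL_n(\mathbb C),\ SL_n(\mathbb H),\ SO(k,l),\ SO_n(\mathbb C),\ Sp_{2n}(\R),\ Sp_{2n}(\mathbb C),\\
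SU(n,n),\ Sp(n,n),\ SO^*(4n),\ E_{6(6)},\ E_{6(-26)},\ E_{7(7)},\ E_{7(-25)},\ E_6(\mathbb C),\ E_7(\mathbb C).
\end{gather*}
Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be a connected semisimple Lie group with trivial centre and no compact factors, and let $\Gamma$ be an irreducible cocompact lattice. Suppose that
\begin{itemize}
\item[---] the real rank of $G$ is at least two,
\item[---] at least one simple factor of $G$ is admissible.
\end{itemize}
Then every non-degenerate quantum limit on $Y$ has a Haar component.
\end{theorem}

It implies an analogue of Theorem~\ref{thmDJ}.

\begin{theorem}\label{open}
Let $G$ and $\Gamma$ be as in Theorem~\ref{main}. Let $\Omega\subset Y$ be open and nonempty, and fix a closed cone of real spectral parameters which meets the walls only at the origin. Then there is $c>0$ such that $\|\phi\|_{L^2(\Omega)}\geqslant c\|\phi\|_{L^2(Y)}$ for every joint eigenfunction $\phi$ with parameter in this cone.
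\end{theorem}

\begin{rem}
The admissible factor may be $SO(1,l)$, and the other factors are unrestricted. Unlike Theorem~\ref{thmAS}, Theorem~\ref{main} gives no numerical bound for the weight of the Haar component.
\end{rem}

In Section~\ref{secpack} we attach to the sequence $\phi_j$ a probability measure $\mu$ on $X$, invariant under a maximal split torus $A$. In Section~\ref{secmain} we define countably many subsets of $X$, called \emph{sheets}, which contain the proper closed orbits allowed by measure rigidity. Theorem~\ref{main} then reduces to the next statement.

\begin{prop}\label{noncon}
The measure $\mu$ is not a sum $\mu_0+\mu_1$ of positive $A$-invariant measures such that $\mu_0$ has zero entropy for all elements of $A$ and $\mu_1$ is carried by the union of the sheets.
\end{prop}

Instead of estimating the entropy of the mass on a sheet, we examine how this mass leaves the sheet. The proof has three steps.
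\begin{itemize}
\item[---] We compare the mass of an eigenfunction at two times which differ by about $\log|\lambda_j|$. Stable slices at the first time and unstable slices at the second are related by a Euclidean Fourier transform (Lemma~\ref{transfer}).
\item[---] We show that a definite part of the mass near a sheet lies at a detectable distance from it, and is displaced essentially along a single root (Lemma~\ref{facet}).
\item[---] The stable slices of this part are much thinner than the sheet itself. Usually a one-dimensional uncertainty principle then gives a contradiction. For $SO(k,l)$ it does not, but there the slices lie near spheres, and we use their curvature.
\end{itemize}

Comparing two times an Ehrenfest time apart is the idea of~\cite{FN,AN,DJ}. Our treatment of the zero entropy part follows the principle found for cat maps in~\cite{FN,Br}. Localized vectors in automorphic representations are used as in~\cite{SV1,NV}, and Lemma~\ref{inv}(a) is a simple instance of a result of~\cite{NV}. Closed orbits are described by the linearization method of~\cite{DM}.

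Several questions remain open. Our argument does not treat groups all of whose factors are of type $BC$, $E_8$, $F_4$ or $G_2$, such as $SU(k,l)$ with $k\ne l$. It gives no lower bound for the weight which is uniform over all limits. It also says nothing about degenerate sequences or noncompact quotients.

Section~\ref{secprel} collects notation and known results. Section~\ref{secpack} contains the analysis of eigenfunctions, and Section~\ref{secmain} the proofs of Proposition~\ref{noncon} and Theorem~\ref{main}. A lemma on root systems and Theorem~\ref{open} are proved in the Appendix.

\section{Preliminaries}\label{secprel}

The conclusion of Theorem~\ref{main} descends from finite covers of $Y$. By the arithmeticity theorem~\cite{Ma}, we may therefore assume that $G=\mathbb G(\R)$, where $\mathbb G$ is a simply connected $\mathbb Q$-almost simple group, and that $\Gamma$ has finite index in $\mathbb G(\mathbb Z)$. The group $G$ may now have compact factors and a finite centre. They are contained in $K$.

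Let $\theta$ be the Cartan involution, $\fg=\mathfrak k\oplus\mathfrak p$ the Cartan decomposition and $B$ the Killing form. We use the inner product $-B(\cdot,\theta\cdot)$. Fix a maximal abelian subspace $\fa\subset\mathfrak p$, and put $A=\exp\fa$ and $M=Z_K(A)$. Let $\fn$ be the sum of the positive root spaces, and $\rho$ the half-sum of the positive roots with multiplicity.

In a non-degenerate sequence $\lambda_j$ is real for large $j$, and $\phi_j$ generates the unitary spherical principal series with this parameter~\cite{SV1}. We regard $\lambda_j$ both as a vector in $\fa$ and as the functional $B(\lambda_j,\cdot)$ on $\fg$. We write
$$h=|\lambda_j|^{-1},\qquad \lambda=h\lambda_j,\qquad \tau=\tfrac12\log(1/h),$$
and usually omit the index $j$. The symbol $o(1)$ refers to $j\to\infty$ with all other parameters fixed. Constants never depend on $j$.

For a function $F$ on a quotient of $G$, put $F^g(x)=F(xg)$ and
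$$\|F\|_\Lip=\|F\|_\infty+\sup_{Z\in\fg,\,|Z|\leqslant1}\|ZF\|_\infty .$$

We use measure rigidity in the following form.

\begin{theom}[M. Einsiedler and E. Lindenstrauss]\label{thmEL}
Let $G$ and $\Gamma$ be as above, with $G$ of real rank at least two. An $A$-invariant ergodic probability measure on $X$ is the Haar measure, or has zero entropy for all elements of $A$, or is supported on a closed orbit $\Gamma\mathbb L(\R)g$, where $\mathbb L$ is a proper reductive $\mathbb Q$-subgroup of $\mathbb G$.
\end{theom}

This is contained in~\cite[Theorem 1.1]{EL}. That theorem provides a reductive $\mathbb Q$-group whose closed orbit supports the measure. It splits this group into a torus, a factor of invariance, factors of rank one and a factor of zero entropy. If the group is $\mathbb G$ itself, only the second or the fourth possibility remains.

\bigskip
Fix an admissible factor $G_1$, with Lie algebra $\fg_1$. Put $\fa_1=\fa\cap\fg_1$ and $A_1=\exp\fa_1$, and let $\Sigma$ be the root system of $\fa_1$. A \emph{grading element} is a nonzero $H\in\fa_1$ with $\alpha(H)\in\{0,\pm1\}$ for all $\alpha\in\Sigma$. The admissible root systems are the reduced ones with a minuscule coweight. So grading elements exist, and for each $\beta\in\Sigma$ there is one with $\beta(H)=1$.

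Given $H$, let $\fu$ and $\bu=\theta\fu$ be the eigenspaces of $\ad H$ for $1$ and $-1$. They are abelian and generate $\fg_1$. Put $n=\dim\fu$ and $a_t=\exp(-tH)$. Then $\|F^{a_t}\|_\Lip\leqslant e^{|t|}\|F\|_\Lip$, and
\begin{equation}\label{comm}
\exp(p)a_t=a_t\exp(e^tp),\qquad \exp(q)a_t=a_t\exp(e^{-t}q)\qquad(p\in\fu,\ q\in\bu).
\end{equation}
The pairing $\omega(q,p)=\lambda([q,p])$ equals $-\alpha(\lambda)B(q,p)$ for $p\in\fg_\alpha$. It is therefore non-degenerate, uniformly for large $j$. For $\cX\subset\fu$ and $\cY\subset\bu$ define
$$\mathcal Ff(q)=\int_\fu e^{i\omega(q,p)}f(p)\,dp,\qquad \gamma(\cY,\cX)=\|1_\cY\mathcal F1_\cX\|^2_{L^2\to L^2}.$$

The last result we quote is due to Wolff~\cite{Wo} for $n=2$ and to Luc\`a and Rogers~\cite{LR} for $n\geqslant3$. A better value of $\kappa$ is given in~\cite{DZ}.

\begin{theom}\label{thmsph}
For $n\geqslant2$ there is $\kappa\in(0,1)$ with the following property. Let $m$ be a positive measure on the unit ball of $\R^n$ with $m(B(x,r))\leqslant M_0r^{n-1/2}$ for all $x$ and $r$. Then for $S\geqslant1$
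$$\int_{\mathbb S^{n-1}}|\widehat m(S\zeta)|^2d\zeta\leqslant CM_0\|m\|\,S^{1-(n-1/2)-\kappa}.$$
\end{theom}

\begin{lemma}\label{euclid}
The quantity $\gamma$ satisfies the following bounds.
\begin{enumerate}[label=(\roman*)]
\item $\gamma(\cY,\cX)\leqslant C\sup_Q\gamma(\cY+B(0,1/S),\cX\cap Q)$, where $Q$ runs over the balls of radius $S$.
\item $\gamma(\cY,\cX)\leqslant C|\cY||\cX|$.
\item Let $e\in\fu$ be a unit vector. If $\omega(\cdot,e)$ varies by at most $\eps$ on $\cY$, and every line parallel to $e$ meets $\cX$ in length at most $S$, then $\gamma(\cY,\cX)\leqslant C\eps S$.
\item Let $n\geqslant2$ and $M_0\geqslant 1$, and let $|\cX\cap B(x,r)|\leqslant M_0r^{n-1/2}$ for all $x,r$. If $\cY$ lies within $\varrho/S$ of a sphere of radius $\varrho\geqslant1$, where $S\geqslant10$, then $\gamma(\cY,\cX)\leqslant CM_0\varrho^{1/2}S^{-\kappa/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
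After a linear change of the variable $p$ with bounded distortion, $\mathcal F$ is the usual Fourier transform.

For (i), cover $\fu$ by balls $Q_i$ of radius $S$ with bounded overlap. Choose functions $\vartheta_i$ with spectrum in $B(0,1/S)$ such that $|\vartheta_i|\geqslant1$ on $Q_i$ and $\sum|\vartheta_i|^2\leqslant C$. If $f$ has spectrum in $\cY$, estimate $\vartheta_if$ on $\cX\cap Q_i$ and sum over $i$. Part (ii) is the Hilbert--Schmidt bound, and (iii) is the same bound on each line parallel to $e$.

For (iv), rescale to $\varrho=1$. This replaces $M_0$ by $M_1=M_0\varrho^{1/2}$. By (i) it suffices to consider $f\geqslant0$ with $\|f\|_2=1$, supported in the intersection of $\cX$ with a ball of radius $S$. Suppose first that $s\leqslant f\leqslant2s$ on its support. Shrinking by the factor $S$ turns $f\,dx$ into a measure of mass at most $1/s$, which satisfies the hypothesis of Theorem~\ref{thmsph} with constant $2sM_1S^{n-1/2}$. Hence
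$$\int_{\mathbb S^{n-1}}|\widehat f(t\zeta)|^2d\zeta\leqslant CM_1S^{1-\kappa}\qquad(1/2\leqslant t\leqslant2).$$
A general $f$ is a sum of $O(\log S)$ such functions and a remainder of bounded $L^1$ norm, namely the part where $f\leqslant S^{-n}$ or $f\geqslant1$. Integration over $|t-1|\leqslant2/S$ finishes the proof.
\end{proof}

\section{Wave packets and an uncertainty inequality}\label{secpack}

Realize the representation generated by $\phi_j$ on functions $f$ on $G$ with $f(\bar nmag)=a^{i\lambda_j-\rho}f(g)$, where $\bar n\in\exp\theta\fn$, $m\in M$, $a\in A$. Restrict these functions to $\exp\fn$, and use the coordinates $y\mapsto\exp(h^{1/2}y)$. This gives an isometry $J:L^2(\fn)\to L^2(X)$ which maps Schwartz functions to smooth functions.

At the point $g\in\exp\fn$, an element $Z\in\fg$ acts as the scalar $(i\lambda_j-\rho)((\Ad(g)Z)_\fa)$ plus the right invariant derivative along $(\Ad(g)Z)_\fn$. These expressions are polynomial in $\log g$. Expanding them, we get for $Z\in\fn\oplus\theta\fn$
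\begin{equation}\label{heis}
h^{1/2}Z(Jf)=J\bigl(\varpi(Z)f+h^{1/2}P_Zf\bigr),\qquad \varpi(Z)=\partial_{Z_\fn}+i\lambda([y,Z]).
\end{equation}
Here $P_Z$ is a first order operator with polynomial coefficients of bounded degree and size $O(|Z|)$. The operators $\varpi(Z)$ satisfy $[\varpi(Z),\varpi(Z')]=i\lambda([Z,Z'])$. Take orthonormal coordinates $y_i$ adapted to the root spaces. Since $\lambda$ stays away from the walls, each $\partial_i$ and each $\sqrt{-1}\,y_i$ equals $\varpi(Z)$ for some $Z$ of bounded norm. By Duhamel's formula,
\begin{equation}\label{duh}
\|(Jf)^{\exp(h^{1/2}Z)}-Je^{\varpi(Z)}f\|_2\leqslant C_fh^{1/2}(1+|Z|)^C.
\end{equation}
For $Z\in\fa$ we have exactly
\begin{equation}\label{dil}
(Jf)^{\exp Z}=e^{i\lambda_j(Z)}JD_Zf,\qquad D_Zf(y)=e^{-\rho(Z)}f(e^{-\ad Z}y).
\end{equation}

Put $\nu_f=|Jf|^2dx$. Let $f_0$ be the $L^2$-normalized multiple of $e^{-|y|^2/2}$, and put $\nu=\nu_{f_0}$. Passing to a subsequence, we assume that $\nu$ converges weakly. Its limit is the measure $\mu$ of Proposition~\ref{noncon}.

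\begin{lemma}\label{inv}
Let $f$ be a Schwartz function, and let $F$ be a real Lipschitz function on $X$, which may depend on $j$.
\begin{enumerate}[label=(\alph*)]
\item If $|F|\leqslant1$ and $h^{1/2}\|F\|_\Lip\to0$, then $\nu_f(F)=\|f\|_2^2\,\nu(F)+o(1)$.
\item For $Z\in\fa$ we have $\bigl|\frac d{dt}\nu_f(F^{\exp tZ})\bigr|\leqslant C_f|Z|h^{1/2}\|F^{\exp tZ}\|_\Lip$.
\end{enumerate}
Both statements are uniform for $f$ in a compact set of Schwartz functions. In particular, $\mu$ is $A$-invariant.
\end{lemma}

\begin{proof}
Let $T_F=J^*FJ$. Integration by parts on $X$ and~\eqref{heis} show that the commutators of $T_F$ with $\partial_i$ and $y_i$ are $O(h^{1/2}\|F\|_\Lip)$, as sesquilinear forms on the Schwartz space. In (a), every weak limit of $T_F$ thus commutes with translations and modulations, so it is a scalar.

For (b), note that the commutator of $T_F$ with $y_i\partial_i+\frac12$ obeys the same bound. By~\eqref{dil}, the derivative at $t=0$ is a linear combination of these commutators evaluated at $(f,f)$. For general $t$, replace $F$ by $F^{\exp tZ}$.
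\end{proof}

We shall also work on covers $\widetilde X=\widetilde\Gamma\backslash G$ with $\widetilde\Gamma\subset\Gamma$. Lifted measures keep their names. If $\cC\subset\widetilde X$ is compact, then each translate $\cC g$ has a bounded number of points over any point of $X$, independently of $g$. Summing over fibres, we see that Lemma~\ref{inv} holds for functions supported in translates of $\cC$, with constants depending on $\cC$.

\begin{lemma}\label{dom}
If $|\phi_j|^2dy\to\bar\mu$, then the projection of $\mu$ to $Y$ is at most $C\bar\mu$.
\end{lemma}

\begin{proof}
Let $b=\dim\fn=\dim K/M$. Take a nonzero radial function $g\geqslant0$ in $C_c^\infty(\mathfrak p)$ with small support, and put
$$u(x)=h^{-b/4}\int_{\mathfrak p}g(Z)e^{-ih^{-1/2}\lambda(Z)}\phi_j(x\exp h^{1/2}Z)\,dZ.$$
For $k\in K$, the number $h^{b/4}u(xk)$ is the Fourier transform of $g(Z)\phi_j(x\exp h^{1/2}Z)$ at the point $h^{-1/2}\Ad(k)\lambda$. The distribution of this point gives mass $O(h^{b/2})$ to every unit ball. So the Plancherel--P\'olya inequality yields
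$$\int_K|u(xk)|^2dk\leqslant C\int g(Z)^2|\phi_j(x\exp h^{1/2}Z)|^2dZ.$$
Thus $\limsup\int F|u|^2\leqslant C\bar\mu(F)$ for every continuous $F\geqslant0$ on $Y$. By Lemma~\ref{inv}(a) and the density of Schwartz functions, it remains to show that $J^{-1}u$ has a nonzero limit in $L^2(\fn)$.

In the induced model $\phi_j$ is, up to a unimodular constant, the function $e^{(i\lambda_j-\rho)\mathsf H}$. Here $\mathsf H:G\to\fa$ is the Iwasawa projection, and $\mathsf H(\exp Z)=Z_\fa+O(|Z|^2)$ for $Z\in\fg$. On $K$, the vector $u$ is therefore the function
$$h^{-b/4}\int g(Z)e^{ih^{-1/2}B(\Ad(k^{-1})\lambda-\lambda,Z)}s_j(k,Z)\,dZ,$$
where $s_j$ converges in $C^\infty$ and $s_j(k,0)=1$. Integration by parts bounds it by $C_Nh^{-b/4}(1+h^{-1/2}\dist(k,M))^{-N}$ for every $N$. So $J^{-1}u$ has uniformly small $L^2$ tails. The same formula shows that $J^{-1}u$ converges locally uniformly, because $\lambda_j(\mathsf H(\exp h^{1/2}y))$ converges. The limit does not vanish at $y=0$ if the support of $g$ is small enough.
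\end{proof}

Now fix a grading element $H$. Let $R=h^{-\delta}$, where $\delta\in(0,1/20)$ is a small constant depending only on $G$. Define
$$\nu^*=\sum_{|\iota|\leqslant n}\int_{q\in\bu,\ |q|\leqslant1}\nu_{\partial_q^\iota e^{\varpi(q)}f_0}\,dq.$$
Lemma~\ref{inv}(b) holds for $\nu^*$. Under the hypotheses of Lemma~\ref{inv}(a), we have $\nu^*(F)\leqslant C\nu(F)+o(1)$ for $F\geqslant0$.

Let $\cC\subset\widetilde X$ be a fixed compact set and $T\geqslant0$ a fixed number. Let $E^-\subset\cC$ and $E^+\subset\widetilde X$ be closed sets, which may depend on $j$. For $x\in\widetilde X$ define the slices
\begin{align*}
\cY_x&=\{q\in\bu:|q|\leqslant1,\ xa_{-\tau}\exp q\in E^-\},\\
\cX_x&=\{p\in\fu:|p|\leqslant R^2,\ xa_{\tau-T}\exp(e^{-T}p)\in E^+\},
\end{align*}
and put
$$\gamma=\sup_x\gamma(\cY_x,\cX_x),\qquad \widehat E=\{x\exp(h^{1/2}p):\cY_x\ne\emptyset,\ p\in\fu,\ |p|\leqslant R^2\}.$$

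\begin{lemma}\label{transfer}
If $0\leqslant F\leqslant1_{E^-}$ and $\|F\|_\Lip\leqslant R^{1/2}$ for large $j$, then
$$\nu(F)\leqslant C\gamma+C\nu^*\{x\in\widehat E:xa_{\tau-T}\notin E^+\}+o(1).$$
The constant $C$ depends on $\cC$, but not on $E^\pm$, $F$ or $T$.
\end{lemma}

\begin{proof}
Let $f_R=D_{(\log R)H}f_0$ and $u=Jf_R$. By~\eqref{dil} and Lemma~\ref{inv}(b),
$$\int F(xa_{-\tau})|u(x)|^2dx=\nu(F^{a_{\log R-\tau}})=\nu(F)+O(R^{-1/2}).$$
Replace $x$ by $x\exp(h^{1/2}q)$ and average over $|q|\leqslant1$. By~\eqref{comm},
\begin{equation}\label{slice}
\nu(F)\leqslant C\int_{\widetilde X}\int_{\cY_x}|u(x\exp h^{1/2}q)|^2dq\,dx+o(1).
\end{equation}

The Gaussian $f_R$ is $f_0$ stretched by $R$ in the coordinates with $\alpha(H)=1$ and compressed by $R$ in those with $\alpha(H)=-1$. The operators $e^{\varpi(p)}$, $p\in\fu$, are the translations in the first group of coordinates and the modulations in the second. Hence
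$$f_R=\int_\fu g(p)e^{\varpi(p)}f_0\,dp,\qquad 0\leqslant g(p)\leqslant CR^{-n/2}e^{-c|p|^2/R^2},$$
for a suitable Gaussian $g$. We have $e^{\varpi(q)}e^{\varpi(p)}=e^{i\omega(q,p)}e^{\varpi(p)}e^{\varpi(q)}$. Put $u_q=Je^{\varpi(q)}f_0$. Then~\eqref{duh} gives
\begin{equation}\label{four}
u(x\exp h^{1/2}q)=\int_{|p|\leqslant R^2}e^{i\omega(q,p)}g(p)\,u_q(x\exp h^{1/2}p)\,dp+r_q(x),
\end{equation}
where $\|r_q\|_{L^2(X)}\leqslant Ch^{1/2}R^C+Ce^{-R}$ for $|q|\leqslant1$. This tends to zero if $\delta$ is small.

Replace $u_q$ by $u_{q'}$ in the integral in~\eqref{four}, and bound its supremum over $|q'|\leqslant1$ by the Sobolev inequality in $q'$. For fixed $q'$ the integral is a Fourier transform in $q$. Split it according to whether $p\in\cX_x$. Use the definition of $\gamma$ for the first part and Plancherel's theorem for the second. If $\rho^*$ denotes the density of $\nu^*$, the main term of~\eqref{four} contributes at most
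$$C\int_{|p|\leqslant R^2}\bigl(\gamma+1_{p\notin\cX_x}\bigr)g(p)^2\rho^*(x\exp h^{1/2}p)\,dp$$
to the inner integral in~\eqref{slice}. Now integrate over the set of $x$ with $\cY_x\ne\emptyset$. This set lies in a translate of a fixed compact set, and $\int g^2\leqslant C$. The lemma follows.
\end{proof}

By~\eqref{comm}, the set $\widehat Ea_{-\tau}$ also lies in a fixed compact set. Suppose that $E^+$ is the lift of a subset of $X$, and that $\psi\geqslant0$ is a fixed Lipschitz function on $X$ equal to $1$ off this subset. Then Lemmas~\ref{transfer} and~\ref{inv} give
\begin{equation}\label{simple}
\nu(F)\leqslant C\bigl(\gamma+\mu(\psi)+e^{-T}\|\psi\|_\Lip\bigr)+o(1).
\end{equation}

\section{Non-concentration on closed orbits}\label{secmain}

We begin with the definition of the sheets. Let $\mathbb L$ be a proper reductive $\mathbb Q$-subgroup of positive dimension. Let $v\in V=\mathrm{End}(\fg)$ be the $B$-orthogonal projection onto its Lie algebra. The orbit $\Gamma v$ lies in a lattice, so it is closed and discrete. The stabilizer of $v$ is the normalizer of this Lie algebra, which is a proper reductive $\mathbb Q$-subgroup. It does not contain $G_1$, since $\mathbb G$ is $\mathbb Q$-almost simple. Only these properties of the orbit and the stabilizer will be used.

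Put $\widetilde X=\Gamma_v\backslash G$, where $\Gamma_v$ is the stabilizer of $v$ in $\Gamma$, and put $w(\Gamma_vg)=g^{-1}v$. Since $X$ is compact, the map $w:\widetilde X\to V$ is proper, and $Gv$ is a closed submanifold. Note that $w(x\exp Z)=\exp(-Z)w(x)$. Decompose $w$ into weight vectors of $\fa_1$:
$$w=w_0+\sum_{\chi\ne0}w_\chi,\qquad d(w)=\max_{\chi\ne0}|w_\chi|.$$
The \emph{sheet} of $v$ is the image in $X$ of the set $\{d(w)=0\}$. There are countably many sheets. We consider only the nonempty ones.

For $w\in Gv$ let $\fl_w$ be the stabilizer of $w$ in $\fg_1$. It is a proper reductive algebraic subalgebra, and it depends smoothly on $w$. If $d(w_*)=0$, then $\fl_{w_*}\supset\fa_1$, and $\fl_{w_*}$ is $\theta$-stable. Indeed, by~\cite{Mo} some Cartan involution of $\fg_1$ preserves both $\fa_1$ and $\fl_{w_*}$, and every Cartan involution preserving $\fa_1$ is $A_1$-conjugate to $\theta$. It follows that $\fu\not\subset\fl_{w_*}$. It also follows that
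\begin{equation}\label{ann}
\omega(q,e)=0\qquad\text{if }q\in\bu\cap\fl_{w_*}\text{ and }e\in\fu\text{ is orthogonal to }\fl_{w_*}.
\end{equation}

Near the set $\{d=0\}$, the inverse function theorem lets us write $w=\exp(\xi)w_*$. Here $d(w_*)=0$, and $\xi\in\bigoplus_{\alpha\in\Sigma}\fg_\alpha$ is orthogonal to $\fl_{w_*}$. For $w$ in a bounded set with $d(w)$ small, this gives
\begin{equation}\label{loc}
|\xi|\asymp d(w),\qquad w_\alpha=\xi_\alpha w_*+O(d^2)\ \ (\alpha\in\Sigma),\qquad w_\chi=O(d^2)\ \ (\chi\notin\Sigma\cup\{0\}).
\end{equation}
Let $Z$ belong to $\fu$ or $\bu$, with $|Z|\leqslant2$. The component of $\exp(-Z)w$ of the same $H$-degree as $Z$ is $-Zw_*+O(d(w))$. Therefore
\begin{equation}\label{slab}
d(w)\leqslant\eps\ \text{ and }\ d(\exp(-Z)w)\leqslant\eps\quad\Longrightarrow\quad\dist(Z,\fl_{w_*})\leqslant C\eps.
\end{equation}

The next lemma finds the mass which is about to leave a sheet. Suppose that the sheet of $v$ has positive $\mu$-measure. Choose $r$ such that
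$$m:=\mu\{x\in\widetilde X:d(w)=0,\ |w_0|\leqslant r\}>0,$$
and take $\cC=\{|w_0|\leqslant r+3,\ d(w)\leqslant1\}$. For $\beta\in\Sigma$, $\Lambda\geqslant2$ and small $\eta_0>0$, put
$$E_\beta=\bigl\{x\in\cC:\ h\leqslant|w_\beta|=d(w)\leqslant\eta_0,\ \ |w_\alpha|\leqslant|w_\beta|^\Lambda\text{ for all }\alpha\in\Sigma\setminus\{\beta\}\bigr\}.$$

\begin{lemma}\label{facet}
For each $\Lambda\geqslant2$ there is $c_0>0$ with the following property. For every small $\eta_0$ there are functions $0\leqslant F_\beta\leqslant1_{E_\beta}$, with $\|F_\beta\|_\Lip\leqslant R^{1/2}$ for large $j$, such that
$$\liminf_{j\to\infty}\sum_{\beta\in\Sigma}\nu(F_\beta)\geqslant c_0.$$
\end{lemma}

\begin{proof}
We first show that the mass cannot stay near the sheet for the whole time $2\tau$. Fix a grading element, a small $\eps$, and $T$ with $e^{-T}\leqslant\eps^2$. Let $\Xi$ be the product of a cutoff in $|w_0|$ and a cutoff in $d(w)$, with values in $[0,1]$. We require that $\Xi=1$ on $\{|w_0|\leqslant r+1,\ d\leqslant\eps\}$, that $\|\Xi\|_\Lip\leqslant C/\eps$, and that $\Xi$ is supported in
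$$E^+=\{|w_0|\leqslant r+2,\ d\leqslant2\eps\}.$$
Put $E^-=\{|w_0|\leqslant r+\frac12,\ d\leqslant e^{-C'T}\}$. Here $C'\geqslant1$ is so large that $d\leqslant e^{-T}$ on $E^-a_T$.

Let $q\in\cY_x$ and $y=xa_{-\tau}\exp q\in E^-$, and let $w_*$ be the point attached to $w(y)$ in~\eqref{loc}. Let $x'=x\exp(h^{1/2}p)$ with $|p|\leqslant R^2$. By~\eqref{comm},
$$x'a_{T-\tau}=ya_T\exp(-e^{-T}q)\exp(he^Tp).$$
So for large $j$ the vector $w(x'a_{T-\tau})$ is within $Ce^{-T}$ of $w_*$. In particular $\Xi^{a_{T-\tau}}=1$ on $\widehat E$.

The component $w_0$ is unchanged by $A_1$. Hence, if $p\in\cX_x$, the vector $w(x'a_{\tau-T})$ is within $C\eps$ of the same point $w_*$. By~\eqref{slab}, the part of $\cX_x$ in any ball of radius $e^T$ lies within $C\eps e^T$ of a translate of $\fu\cap\fl_{w_*}$. Likewise $\cY_x$ lies within $Ce^{-T}$ of a translate of $\bu\cap\fl_{w_*}$. Choose a unit vector $e\in\fu$ orthogonal to $\fl_{w_*}$. Then~\eqref{ann} and Lemma~\ref{euclid}(i),(iii) give $\gamma\leqslant C\eps$. Apply Lemma~\ref{transfer} to a fixed function $F$ equal to $1$ on the set defining $m$. We obtain
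$$m\leqslant C\eps+C\nu^*\bigl((\Xi^{a_{T-\tau}}-\Xi^{a_{\tau-T}})_+\bigr)+o(1).$$

Let $I$ be a large integer, which will depend on $\Lambda$ but not on $\eps$. Put $s=2(\tau-T)/I$ and $\Theta=(\Xi-\Xi^{a_s})_+$. The function in the last display is at most $\sum_{i=0}^{I-1}\Theta^{a_{T-\tau+is}}$. We have $\|\Theta^{a_t}\|_\Lip\leqslant C\eps^{-1}(e^{|t|}+e^{|t+s|})$. So Lemma~\ref{inv} gives
$$m\leqslant C\eps+CI\bigl(\nu(\Theta)+e^{-T}/\eps\bigr)+o(1).$$
Thus for all small $\eps$
\begin{equation}\label{shallow}
\liminf\nu(\Theta)\geqslant m/(2CI).
\end{equation}
If $\Theta(x)>0$, then $|w_0|\leqslant r+2$, $d(w(x))\leqslant2\eps$ and $d(w(xa_s))\geqslant\eps$. For large $j$ this implies $h^{C/I}\leqslant d(w(x))\leqslant2\eps$.

\smallskip
Next we move such a point $x$ by $A_1$ until one root dominates. Put $D=-\log d(w(x))$, and for $Z\in\fa_1$ put
$$\ell_\alpha(Z)=-\log|w_\alpha(x\exp(-Z))|=-\log|w_\alpha(x)|-\alpha(Z).$$
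The value $+\infty$ is allowed. By~\eqref{loc}, $\min_{\alpha\in\Sigma}\ell_\alpha(0)=D$. We claim that there are $C_1=C_1(\Lambda,\Sigma)$, a root $\beta$, and a ball of radius $D/C_1$ inside $B(0,C_1D)$, on which
\begin{equation}\label{ball}
D/C_1<\ell_\beta<D,\qquad \ell_\alpha>(\Lambda+1)\ell_\beta\quad(\alpha\ne\beta).
\end{equation}

By scaling, assume $D=1$. The polyhedron $\{\min\ell_\alpha\geqslant0\}$ has nonempty interior and is not the whole space, so it has a facet. Since $\Sigma$ is reduced, exactly one $\ell_\beta$ vanishes at a relative interior point of this facet. Near that point there is a closed ball on which~\eqref{ball} holds for some $C_1$. The same ball works for nearby values of $(\ell_\alpha(0))\in[1,\infty]^\Sigma$. The set of these values with minimum $1$ is compact, so $C_1$ can be chosen uniformly.

On a segment from $0$ to this ball, all root components of $w$ are at most $e^{-D/C_1}\leqslant(2\eps)^{1/C_1}$. By~\eqref{loc} and continuity, $d$ equals the largest root component along the segment. So for $Z$ in the ball, $x\exp(-Z)$ belongs to
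$$E'_\beta=\bigl\{|w_0|\leqslant r+2,\ h^{C/I}\leqslant|w_\beta|=d\leqslant(2\eps)^{1/C_1},\ |w_\alpha|\leqslant|w_\beta|^{\Lambda+1}\ (\alpha\in\Sigma\setminus\{\beta\})\bigr\}.$$
Take $\eps$ with $(2\eps)^{1/C_1}\leqslant\eta_0/2$. Then the $ch^{C\Lambda/I}$-neighbourhood of $E'_\beta$ lies in $E_\beta$. So for large $I$ there are functions $1_{E'_\beta}\leqslant F_\beta\leqslant1_{E_\beta}$ with $\|F_\beta\|_\Lip\leqslant R^{1/2}$.

Let $\varrho=CC_1I^{-1}\log(1/h)$ be the upper bound for $C_1D$. The Hardy--Littlewood maximal inequality on $\fa_1$ gives, for every $x\in\widetilde X$,
$$\int_{|Z|\leqslant\varrho}\Theta(x\exp(-Z))\,dZ\leqslant C(\Lambda)\sum_\beta\int_{|Z|\leqslant2\varrho}F_\beta(x\exp(-Z))\,dZ.$$
Integrate this against $\nu$. If $I$ is large, all the translates which occur have Lipschitz norm at most $h^{-1/4}$. By Lemma~\ref{inv}(b), $\nu(\Theta)\leqslant C(\Lambda)\sum_\beta\nu(F_\beta)+o(1)$. Together with~\eqref{shallow}, this proves the lemma.
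\end{proof}

We need one algebraic fact, proved in the Appendix. Call a subalgebra $\fl\subset\fg_1$ \emph{exceptional} if $\fg_1=\so(k,l)$ with $k<l$, and $\fl$ is the sum of $\so(W^\perp)$ and a subalgebra of $\so(W)$. Here $W\subset\R^{k,l}$ is a negative definite subspace with $0<\dim W<l-k$. A sheet is exceptional if its algebras $\fl_w$ are. Given $\beta$ and $H$ with $\beta(H)=1$, put
$$\Delta=\{\alpha\in\Sigma:\ \alpha(H)=1,\ \alpha\ne\beta,\ \langle\alpha,\beta\rangle>0\}.$$

\begin{lemma}\label{alg}
Let $\fl$ be a proper $\theta$-stable subalgebra of $\fg_1$. Suppose that it contains $\fa_1$, all $\fg_\alpha$ with $\alpha\in\Delta$, and a nonzero vector of $\fg_\beta$. Then $\fl$ is exceptional.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{noncon}]
Suppose that $\mu=\mu_0+\mu_1$ as in the statement. Let $\sigma>0$. Choose finitely many sheets of positive measure and a number $r'$ such that the images of the sets $\{d=0,\ |w_0|\leqslant r'\}$ carry all of $\mu_1$ except for mass $\sigma$. Constants which depend on this choice are written $C_\sigma$.

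Let $\cN(\eps)\subset X$ be the union of the images of the corresponding sets $\{d\leqslant\eps,\ |w_0|\leqslant r'+1\}$. There is a function $0\leqslant\psi_\eps\leqslant1$, equal to $1$ off $\cN(\eps)$, with
$$\mu_1(\psi_\eps)\leqslant\sigma,\qquad\|\psi_\eps\|_\Lip\leqslant C_\sigma/\eps.$$
By~\eqref{slab} and the discreteness of the orbits $\Gamma v$, the following holds for all $x\in X$.
\begin{itemize}
\item[$(*)$] The set $\{p\in\fu:|p|\leqslant1,\ x\exp p\in\cN(\eps)\}$ lies within $C_\sigma\eps$ of a union of at most $C_\sigma$ translates of proper subspaces $\fu\cap\fl_{w'_*}$. The points $w'_*$ belong to fixed compact parts of the sets $\{d=0\}$ for the chosen sheets.
\end{itemize}

We first show that $\mu_0=0$. Fix a grading element and a finite partition of $X$ into sets of diameter at most $r_1$, where $r_1$ is small compared with the injectivity radius. The join of its translates by $a_t$, $t\in\mathbb Z\cap[-N,N]$, has $\mu_0$-entropy $o(N)$. So for large $N$ there is a union $\mathcal B$ of at most $e^{N/4}$ atoms of the join with $\mu_0(X\setminus\mathcal B)\leqslant\sigma$.

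Let $E^-$ be the closed $r_1e^{-N}$-neighbourhood of $\mathcal B$. Points in the neighbourhood of one atom stay within $3r_1$ of each other at all these times. So by~\eqref{comm}, $E^-$ meets any unit ball of an orbit of $\exp\fu$ or $\exp\bu$ in a set covered by $Ce^{N/4}$ balls of radius $e^{-N}$. Take $\widetilde X=X$, $E^+=E^-\cup\cN(e^{-N})$ and $T=N+N/(4n)$. By $(*)$ and Lemma~\ref{euclid}(i),(ii),
$$\gamma\leqslant C_\sigma\,e^{N/4-nN}\,e^{nT-3N/4}=C_\sigma e^{-N/4}.$$
Choose $1_{\mathcal B}\leqslant F\leqslant1_{E^-}$ with $\|F\|_\Lip\leqslant Ce^N$, and apply~\eqref{simple} with $\psi=\min(\psi_{e^{-N}},1-F)$. This gives
$$\mu_0(X)-\sigma\leqslant C\sigma+C_\sigma e^{-N/(4n)}.$$
Let $N\to\infty$ and then $\sigma\to0$. We get $\mu_0=0$, so $\mu=\mu_1$.

\bigskip
\textbf{Case 1. No sheet of positive measure is exceptional.} Fix a sheet of positive measure, and apply Lemma~\ref{facet} with $\Lambda=2$ and $\eta_0=e^{-T}$. Given $\beta$, choose $H$ with $\beta(H)=1$. Let $E^-=E_\beta$, and let $E^+$ be the lift of $\cN(\eps)$.

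Fix a point of $\cY_x$, with vector $w$, and put $\eta=|w_\beta|$. Any other point of $\cY_x$ has vector $w'=\exp(-q)w$ with $q\in\bu$, $|q|\leqslant2$. By~\eqref{loc} and the definition of $E_\beta$,
\begin{equation}\label{top}
w=w_0+w_\beta+O(\eta^2),\qquad w'_\beta=w_\beta+O(\eta^2).
\end{equation}
Also $\xi_\beta w_*\ne0$ in~\eqref{loc}. So the orthogonal complement $\mathfrak c$ of $\fl_{w_*}\cap\fg_\beta$ in $\fg_\beta$ is nonzero.

Let $\alpha\in\Delta$. Then $\beta-\alpha$ is a root of $H$-degree zero, so $w_0$ does not contribute to $w'_{\beta-\alpha}$. Hence
$$O(\eta^2)=w'_{\beta-\alpha}=-q_{-\alpha}w_\beta+O(\eta^2).$$
A nonzero element of $\fg_{-\alpha}$ is the lowering operator of an $\mathfrak{sl}_2$-triple, for which the $\beta$-weight space has positive weight. It is therefore injective on this space, and $|q_{-\alpha}|\leqslant C\eta$. Combine this with~\eqref{slab} and~\eqref{ann}. We find that $\omega(\cdot,e)$ varies by at most $Ce^{-T}$ on $\cY_x$, for every unit vector
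$$e\in\mathfrak e:=\mathfrak c\oplus\bigoplus_{\alpha\in\Delta}\fg_\alpha.$$

By Lemma~\ref{alg}, $\mathfrak e$ is contained in none of the algebras $\fl_{w'_*}$ in $(*)$. The spaces $\mathfrak e$ and $\fl_{w'_*}$ have locally constant dimensions and vary continuously over compact sets of parameters. So for each $w'_*$ there is a unit vector $e\in\mathfrak e$ with $\dist(e,\fl_{w'_*})\geqslant1/C_\sigma$. Apply Lemma~\ref{euclid}(i) with $S=e^T$, and then (iii) to each of the slabs in $(*)$. This gives $\gamma\leqslant C_\sigma\eps$. Summing~\eqref{simple} over $\beta$, we obtain
$$c_0\leqslant C\sigma+C_\sigma(\eps+e^{-T}/\eps).$$
The constants $c_0$ and $C$ do not depend on $\sigma$, $\eps$ or $T$. Choosing these three parameters in this order gives a contradiction.

\bigskip
\textbf{Case 2. Some sheet of positive measure is exceptional.} Fix such a sheet. Now $\fg_1=\so(k,l)$ with $l\geqslant k+2$, so $n\geqslant2$. Write vectors of $\R^{k,l}$ as $z=z_0+\sum_{1\leqslant|i|\leqslant k}z_i\epsilon_i$, with quadratic form
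$$Q(z)=2\sum_{i=1}^kz_iz_{-i}-|z_0|^2.$$
Here $z_0\in\R^{l-k}$ has weight zero, and $\epsilon_i$ has weight $e_i$, with $e_{-i}=-e_i$.

The subspace $W=W(w)$ is the largest negative definite $\fl_w$-invariant subspace. So it depends equivariantly on $w\in Gv$. Let $P(w)$ be the $Q$-orthogonal projection onto it. Replace $v$ by $(v,P(v))\in V\oplus\mathrm{End}(\R^{k,l})$. The stabilizer and the sheet are unchanged, and the $\Gamma$-orbit is still closed and discrete.

If $d(w_*)=0$, then $W(w_*)\subset\R^{l-k}$. So for bounded $w$ with $d(w)$ small, an orthonormal basis $z^s$ of $W(w)$ has nearly orthonormal parts $z_0^s$. The block of $P(w)$ from $\R^{l-k}$ to $\R\epsilon_i$ is $y\mapsto\sum_s\langle y,z^s_0\rangle z_i^s\epsilon_i$, and it has weight $e_i$. Therefore
\begin{equation}\label{coord}
|z_i|\leqslant C|w_{e_i}|\qquad\text{for all }z\in W(w)\text{ with }Q(z)=-1.
\end{equation}

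Apply Lemma~\ref{facet} with $\Lambda=2/\kappa$. All long root spaces lie in $\fl_{w_*}$, so by~\eqref{loc} $E_\beta$ is empty for long $\beta$. By symmetry, consider $\beta=e_1$. Let $H$ act by $\pm1$ on $\epsilon_{\pm1}$ and by zero on their orthogonal complement $V'$. The map $q\mapsto q\epsilon_1$ is a similarity from $\bu$ onto $V'$, for the Euclidean norm of $V'$. Let $E^-=E_\beta$.

We claim that each slice $\cY_x$ lies near a sphere. Use the notation of~\eqref{top}. In~\eqref{loc} we have $\xi=\epsilon_1\wedge z_*+O(\eta^2)$, with $z_*\in W(w_*)$ and $|z_*|\asymp\eta$. So the vector $z=\exp(\xi)z_*/|z_*|\in W(w)$ satisfies $Q(z)=-1$ and $|z_1|\asymp\eta$. The vector $z'=\exp(-q)z$ lies in $W(w')$. By~\eqref{coord} and~\eqref{top}, $z'_i=O(\eta^\Lambda)$ for all $i\ne0,1$. Since $Q(z')=-1$, the $V'$-component of $z'$ has Euclidean length $1+O(\eta^\Lambda)$. This component equals $z_{V'}-z_1q\epsilon_1$. Hence
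\begin{equation}\label{sphere}
\cY_x\text{ lies within }C\eta^{\Lambda-1}\text{ of a sphere of radius }\asymp1/\eta,\qquad\text{for some }\eta\leqslant\eta_0.
\end{equation}

We now choose $E^+$ with slices that are thin at all scales. Fix $N$ large in terms of $\sigma$, and put $L=\lceil2N^{-1}\log R\rceil+2$. Let $E^+$ be the lift of the set of $x\in X$ with the following property: for each $1\leqslant b\leqslant L$, at most $b/4$ of the points $xa_{-iN}$, $0\leqslant i<b$, lie outside $\cN(e^{-N})$.

Consider the set $\{p:x\exp p\in E^+\}$ in a ball of radius $\varrho=e^{(b-1)N}$. Fix the set of indices $i<b$ for which $x\exp(p)a_{-iN}\in\cN(e^{-N})$. There are at most $2^b$ choices. Pass successively from balls of radius $e^{iN}$ to balls of radius $e^{(i-1)N}$. By $(*)$, the number of balls is multiplied by at most $C_\sigma e^{(n-1)N}$ at the chosen indices, and by at most $Ce^{nN}$ at the others. So the volume of the set is at most
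$$(2C_\sigma)^be^{-3bN/4}\varrho^n\leqslant\varrho^{n-1/2},$$
if $N$ is large enough. Thus every $\cX_x$ satisfies the hypothesis of Lemma~\ref{euclid}(iv), with $M_0=M_0(N,T)$. By~\eqref{sphere} and the choice of $\Lambda$,
\begin{equation}\label{gsph}
\gamma\leqslant CM_0(N,T)\,\eta_0^{1/2}.
\end{equation}

It remains to bound the mass outside $E^+$. Put $\psi=\psi_{e^{-N}}$, and define on $X$
$$\Psi=\max_{1\leqslant b\leqslant L}\frac1b\sum_{i=0}^{b-1}\psi^{a_{-iN}},\qquad\Phi=\min\bigl(1,(8\Psi-1)_+\bigr).$$
Then $\Phi=1$ off $E^+$. The discrete maximal inequality gives
$$\sum_{0\leqslant i<L}\Phi^{a_{-iN}}\leqslant C\sum_{0\leqslant i<2L}\psi^{a_{-iN}}.$$
We have $\|\Phi^{a_t}\|_\Lip\leqslant C\|\psi\|_\Lip(e^{|t|}+e^{|t-LN|})$ and $e^{2LN}=O(R^4)=o(h^{-1/4})$. So Lemma~\ref{inv} gives first $\nu^*(\Phi)\leqslant C\sigma+o(1)$, and then
$$\nu^*(\Phi^{a_{\tau-T}})\leqslant C\sigma+C_\sigma e^{N-T}+o(1).$$
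Insert this and~\eqref{gsph} into Lemma~\ref{transfer}, and sum over $\beta$. We obtain
$$c_0\leqslant C\sigma+C_\sigma e^{N-T}+CM_0(N,T)\,\eta_0^{1/2}.$$
Choosing $\sigma$, $N$, $T$ and $\eta_0$ in this order gives a contradiction. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Decompose $\mu$ into $A$-ergodic components. Suppose that a component is supported on $\Gamma\mathbb L(\R)g$, as in Theorem~\ref{thmEL}. Since $A$ is connected, $gAg^{-1}\subset\mathbb L(\R)$. So $A$ fixes $g^{-1}v$, where $v$ is the vector attached to $\mathbb L$, and the component is carried by the sheet of $v$.

If the Haar measure had weight zero in the decomposition, Theorem~\ref{thmEL} would give a splitting $\mu=\mu_0+\mu_1$ forbidden by Proposition~\ref{noncon}. Hence $\mu\geqslant c\,dx$ for some $c>0$. By Lemma~\ref{dom}, $\bar\mu$ has a Haar component.
\end{proof}

\section{Appendix}

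\begin{proof}[Proof of Lemma~\ref{alg}]
If $\fl$ contains a nonzero $Z\in\fg_\alpha$, it contains $Z+\theta Z$. So the reflection in $\alpha$ is induced by an inner automorphism which preserves $\fl$. We check that the reflections in $\Delta\cup\{\beta\}$ generate the Weyl group of $\Sigma$.

In type $B_k$, the roots of degree one are $e_1$ and $e_1\pm e_i$, and we may take $\beta=e_1$ or $\beta=e_1+e_2$. Then $\Delta\cup\{\beta\}$ contains $e_1$ and all $e_1+e_i$ with $i\geqslant2$, and these suffice. In type $C_k$, the roots of degree one are $e_i+e_{i'}$, and we may take $\beta=2e_1$ or $\beta=e_1+e_2$. Then $\Delta\cup\{\beta\}$ contains $2e_1$ and all $e_1+e_i$, and these suffice.

Now let $\Sigma$ be simply laced. Two roots of degree one have a nonnegative inner product. Let $\beta'$ be a root of degree one orthogonal to $\beta$. By irreducibility, the roots not orthogonal to $\beta$ span $\fa_1^*$, so one of them is not orthogonal to $\beta'$. Reflecting it in $\beta$ or $\beta'$ if necessary, we get a root $\alpha$ which has positive inner product with both. Then $\alpha'=\beta+\beta'-\alpha$ is a root with the same property. The degrees of $\alpha$ and $\alpha'$ add up to $2$, so both belong to $\Delta$. Hence $\beta'=\alpha+\alpha'-\beta$ lies in the subsystem generated by $\Delta\cup\{\beta\}$. This subsystem thus contains all roots of degree one. Every root of degree zero is a difference of two of those, so the subsystem is $\Sigma$.

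It follows that $\dim(\fl\cap\fg_\alpha)$ depends only on the length of $\alpha$. Regard all roots of a simply laced system as short. The short root spaces generate $\fg_1$. Indeed, a long root is a sum $\alpha+\alpha'$ of orthogonal short roots, and $[\fg_\alpha,\fg_{\alpha'}]=\fg_{\alpha+\alpha'}$ by $\mathfrak{sl}_2$-theory. Since $\fl$ is proper, $\Delta$ contains no short root. By the description above, this happens only if $\Sigma$ is of type $B_k$ and $\beta$ is short. Here we count $A_1$ as $B_1$ and $C_2$ as $B_2$. In this case $\fl$ contains all long root spaces and meets all short ones.

By the classification~\cite[Appendix C]{Kn}, $\fg_1$ is $\so(k,l)$ with $l>k$, or $\so(2k+1,\mathbb C)$ with $k\geqslant2$, or $\mathfrak{sp}(2,2)$. In the last two cases the long root spaces generate $\so(2k,\mathbb C)$ and $\mathfrak{sp}(1,1)^2$ respectively. These contain the centralizer of $\fa_1$, which acts irreducibly on each short root space. Then $\fl=\fg_1$, which is excluded.

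In the first case $\fl\cap\fg_{e_1}=\epsilon_1\wedge W'$, where $0\ne W'\subsetneq\R^{l-k}$. Applying $\theta$ and the long root spaces, we get $\fl\cap\fg_{e_i}=\epsilon_i\wedge W'$ for all $i$. So $\fl$ contains $\so(W^\perp)$, where $W$ is the orthogonal complement of $W'$ in $\R^{l-k}$. The rest of $\fl$ lies in $\so(l-k)$ and preserves $W'$. Thus $\fl$ is exceptional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{open}]
Suppose that there are normalized joint eigenfunctions $\phi_j$, with parameters in the cone, such that $\|\phi_j\|_{L^2(\Omega)}\to0$. If the parameters are bounded, the functions $\phi_j$ lie in a finite-dimensional space of real analytic functions. A subsequence then converges to a nonzero analytic function which vanishes on $\Omega$, and this is impossible. Otherwise some subsequence is non-degenerate and has a quantum limit $\bar\mu$ with $\bar\mu(\Omega)=0$. This contradicts Theorem~\ref{main}.
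\end{proof}

\end{document}
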